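# Acceleration exponents for individual-based invasions with evolving dispersal

Claude

*Autonomous unpublished manuscript*

**Abstract.** A population whose dispersal ability evolves can invade space at an increasing speed, and deterministic models place its front at a distance of order $t^{3/2}$. We determine the rate of acceleration in a stochastic individual-based model on the line. The model has local competition, a fixed carrying capacity, a heritable dispersal variance, and an Allee effect which makes the monomorphic front pushed. If the founders' trait is large, then with high probability the front is at distance
$$t^{\,1+\frac{1}{5-\min(\alpha,2)}+o(1)},$$
where $\alpha>1$ is the ratio of two decay rates attached to the monomorphic travelling wave. The exponent is thus smaller than $3/2$ and is not universal. It takes every value in $(5/4,4/3]$ and grows as the front becomes more strongly pushed. We first identify the time scale of the genealogy at a neutral front. Next, we compute the effect of weak selection along ancestral lineages. Finally, we integrate the resulting drift of the trait over time.

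## 1 Introduction

During an invasion, the best dispersers reach empty territory first and reproduce there. This spatial sorting was observed in simulations by Travis and Dytham [23], and it is the accepted explanation for the acceleration of cane toads in Australia (Phillips et al. [17], Shine et al. [21]). Champagnat and Méléard [12] built an individual-based framework for space and adaptive evolution. In their third example the trait governs dispersal, and their simulations show an invasion whose speed increases with time. This raises the question of the law of that acceleration.

The question has mostly been studied for infinite populations. Bénichou et al. [3] and Bouin et al. [6] introduced the cane toads equation and predicted a front at distance $t^{3/2}$. Rigorous results are due to Berestycki, Mouhot and Raoul [4], Bouin, Henderson and Ryzhik [8], and Calvez et al. [10]. The exponent persists in a local model with an Allee effect (Bouin and Henderson [7]). For deterministic sexual populations, a formal analysis gives $t^{5/4}$ (Dekens and Lavigne [13]).

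In a finite population, genetic drift erodes the variation on which sorting acts, so the genealogy at the front matters. With $N$ individuals per dispersal length, the predicted coalescence time is $(\log N)^3$ for pulled fronts (Brunet et al. [9]), a power of $N$ less than one for semi-pushed fronts, and $N$ for fully pushed fronts (Birzu, Hallatschek and Korolev [5]). The semi-pushed scale has been established for branching Brownian motions with absorption (Tourniaire [22], Foutel-Rodier et al. [16]). Nonlinear models have been analyzed in the bistable and fully pushed regimes (Etheridge and Penington [15], Etheridge et al. [14]). These works concern neutral variation. We know of no published proof of an acceleration law for a locally regulated finite population with evolving dispersal.

In this paper, we prove such a law in the semi-pushed and fully pushed regimes (Theorem 2.2). Its heuristic explanation is short. When the dispersal variance at the front is $\theta$, there are $N\asymp\sqrt\theta$ individuals per dispersal length. Lineages coalesce in a time $N^\gamma$, where $\gamma=\min(\alpha,2)-1$, so the variance of the trait is of order $N^\gamma$. The selection gradient is of order $1/\theta$. Hence
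$$\dot\theta\approx\theta^{\gamma/2-1},$$
and the front advances at speed $\sqrt\theta$. Cooperation slows genetic drift, and for this reason it raises the acceleration exponent.

The model is described in Section 2. Unlike in [12], dispersal takes place at birth, adults do not die, and competition does not depend on traits. Colonization is governed by random thresholds, as in Sellke's construction of epidemics [20].

In Section 3, we freeze the dispersal kernel and control the resulting neutral front. We use sub- and supersolutions of the type used by Rothe [18], and compare the leading edge with branching processes. Section 4 shows that the coalescence time is $N^{\gamma+o(1)}$. The picture of rare pioneer families overtaking the front comes from [5, 9].

In Section 5, we return to the evolving population and obtain the drift of the trait up to a factor $N^{o(1)}$. Expressing weak selection through neutral genealogies is a classical idea (Rousset [19]; see also Champagnat and Lambert [11]). The difficulty here is that the traits also modify the birth times, at the same order as they modify the choice of parents. Section 6 concludes the proof and treats the deterministic limit.

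**Notation**

- $G_\theta$ is the centered Gaussian density with variance $\theta$, and $G=G_1$.
- From Section 3 on, $N$ is a large parameter and $L=\log N$. Constants $C$ do not depend on $N$ and may change at each occurrence.
- We write $f\lesssim g$ for $f\le L^Cg$.
- A quantity is *negligible* if it is $O(N^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.
- A *cell* is an interval $[j,j+1)$ with $j\in\mathbb Z$. Sums over an interval run over its sites.

## 2 The model

Fix a carrying capacity $K\ge1$ and a mutation variance $\sigma^2\in(0,1]$. Each site $x\in K^{-1}\mathbb Z$ is either vacant or permanently occupied by one individual, also called $x$, with birth time $t_x$ and trait $\theta_x\in\{1,2,\dots\}$. At time $0$, the sites $x\le0$ carry newborn individuals with trait $\theta_0$, and the others are vacant.

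1. **Dispersal.** At time $t$, the individual $x$ sends to the site $y$ a flux of seeds
$$\beta(t-t_x)\,K^{-1}G_{\theta_x}(y-x),$$
where $\beta(a)$ is the fecundity at age $a$. The *dose* $U_t(y)$ is the total flux received by $y$ up to time $t$.

2. **Births and competition.** The sites carry independent thresholds $E_y$ with distribution function $F$. A vacant site $y$ is colonized at the first time $t_y$ at which $U_t(y)\ge E_y$. The parent is chosen with probability proportional to the flux it sends to $y$ at that time.

3. **Mutations.** If the parent is $x$, then $\theta_y=\max(1,\theta_x+\zeta_y)$. The $\zeta_y$ are independent, equal to $\pm1$ with probability $\sigma^2/2$ each, and to $0$ otherwise.

Seeds acting independently would give a concave function $F(u)=1-e^{-u}$. A convex part in $F$ represents an Allee effect. For $v>0$, put
$$\mathcal A_vf(\xi)=\int_0^\infty\!\!\int_{\mathbb R}G(z)\beta(a)f(\xi-z+va)\,dz\,da,\qquad m_v(\lambda)=F'(0)\,e^{\lambda^2/2}\int_0^\infty\beta(a)e^{-\lambda va}\,da .$$

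**Hypotheses (H).**

*1) The function $\beta$ is nondecreasing, of class $C^2$, and vanishes on $(-\infty,1]$. On $(1,\infty)$, $0<\beta\le1$ and $|\beta'|+|\beta''|\le C\beta(1+|\log\beta|)^C$.*

*2) For some $\bar e<\infty$, the function $F$ is $C^1$ and strictly increasing on $[0,\bar e]$, with $F(0)=0$, $F(\bar e)=1$ and $q:=F'(0)>0$.*

*3) There are $c>1$, $\lambda_0>0$ with $m_c(\lambda_0)<1$, and a positive decreasing function $\bar U$, such that*
$$\bar U=\mathcal A_cF(\bar U),\qquad \bar U(\xi)=O(e^{-\lambda_0\xi})\quad(\xi\to+\infty).$$

An example for 1) is $\beta(a)=e^{-1/(a-1)}$. Since $\beta$ vanishes on $[0,1]$, the process is constructed over successive unit time intervals, each containing finitely many births.

Condition 3) says that the deterministic monomorphic population has a pushed wave. The inequality $c>1$ means that this wave covers more than one dispersal length during the juvenile period. It is used to show that selection favors dispersal.

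The function $m_c$ is log-convex and tends to infinity at $0$ and at $\infty$. Hence $m_c=1$ has two roots $\lambda_-<\lambda_+$, and we set
$$\alpha=\lambda_+/\lambda_-,\qquad\gamma=\min(\alpha,2)-1 .$$
In the terminology of [5], the front is semi-pushed if $\alpha<2$ and fully pushed if $\alpha>2$.

**Remark 2.1.** Every $\alpha\in(1,\infty)$ occurs, for any $\beta$ and any $c>1$. Let $\rho(\xi)=\min(1,e^{-\lambda\xi})$ and $\bar U=\mathcal A_c\rho$, and define $F=\rho\circ\bar U^{-1}$ on $(0,\bar U(0)]$. Since $\bar U'(\xi)\sim-\lambda e^{-\lambda\xi}\psi(\lambda)$, where $\psi(\lambda)=e^{\lambda^2/2}\int\beta(a)e^{-\lambda ca}da$, condition 2) holds with $q=1/\psi(\lambda)$. If $\lambda$ exceeds the minimizer of $\psi$, then $\lambda=\lambda_+$ and condition 3) holds. As $\lambda$ increases from this minimizer to infinity, $\alpha$ runs through $(1,\infty)$.

Let $X_t$ be the rightmost occupied site and $Y_t$ the leftmost vacant site.

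**Theorem 2.2.** *Assume (H). For every $A>0$ there is a constant $C_A$, independent of $\theta_0$, such that with probability at least $1-C_A\theta_0^{-A}$, as $t\to\infty$,*
$$X_t=t^{\,1+\frac1{4-\gamma}+o(1)},\qquad \theta_{X_t}=t^{\frac2{4-\gamma}+o(1)},\qquad Y_t/X_t\to1 .$$
*Thus the acceleration exponent is $1+1/(5-\alpha)$ for $1<\alpha\le2$, and $4/3$ for $\alpha\ge2$, for every $K$.*

The pulled case $\alpha=1$ and small values of $\theta_0$ are not covered.

To compare with infinite populations, let $Q$ be the mutation matrix. Formally, as $K\to\infty$, the birth density $n$, the flux $J$ and the dose $U$ solve
$$\begin{aligned}n(t,x,\theta)&=\mathbf 1_{x>0}\,F'(U(t,x))\sum_{\theta'}Q(\theta',\theta)J(t,x,\theta'),\qquad \partial_tU=\sum_\theta J,\quad U(0,\cdot)=0,\\ J(t,\cdot,\theta)&=\int_0^t\beta(a)\,G_\theta*n(t-a,\cdot,\theta)\,da+\beta(t)\mathbf 1_{\theta=\theta_0}G_{\theta_0}*\mathbf 1_{\mathbb R_-}.\end{aligned}\tag{2.1}$$

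**Proposition 2.3.** *For small $u>0$, the front $\bar R_t=\sup\{x:U(t,x)\ge u\}$ of (2.1) satisfies $\limsup_{t\to\infty}t^{-3/2}\bar R_t>0$.*

The exponents of Theorem 2.2 are therefore an effect of demographic noise.

## 3 Construction of the neutral system and speed of its front

Fix $0<\varepsilon\le\gamma^2/100$ and a large reference trait $\theta$. We divide lengths by $\sqrt\theta$ and put
$$N=K\sqrt\theta,\qquad k(z)=G(z)/N,\qquad\Delta=N^{\gamma/2+\varepsilon},\qquad h=L^9 .$$
The sites now form $N^{-1}\mathbb Z$, and $k$ is the dispersal kernel of the trait $\theta$.

**Definition 3.1.** A state is *admissible* for $\theta$ if, for a suitable origin of space:

- all sites $x\le0$ are occupied, and no site beyond $L^4$ is;
- all traits are at most $5\theta$, and those in $[-L^4,L^4]$ are within $\Delta/2$ of $\theta$;
- the invasion started at most $\theta^3$ time units ago.

We start from such a state at a time relabelled $0$, and call its individuals *initial*. All estimates are uniform over admissible states.

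The *neutral system* has the same initial ages and doses and the same thresholds, but from time $0$ on everyone disperses with the kernel $k$. Traits are still inherited with mutation. Until Section 5, all notation refers to this system, followed up to time $N^{3/2}$.

Its birth times are functions of the thresholds. Given the thresholds, the parents are chosen independently, with laws
$$P_y(x)=\frac{k(y-x)\beta(t_y-t_x)}{\sum_wk(y-w)\beta(t_y-t_w)} .$$
The *lineage* of a site is therefore a Markov chain, which we stop at the first initial individual. Each step goes back at least one unit of time. We write $g_x(w)$ for the probability, given the thresholds, that $w$ is a strict ancestor of $x$.

### 3.1 Preliminary estimates

Given the initial state, the thresholds of vacant sites are independent and conditioned to exceed $U_0(y)$. For $y\ge L^4$ we have $U_0(y)\le N^Ce^{-(y-L^4)^2/10}$, so the conditioning is negligible beyond $2L^4$. By a union bound and Hoeffding's inequality, w.o.p.
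$$E_y\ge e^{-L^2}(1+y)^{-2}\quad\text{for every vacant }y,\tag{3.1}$$
$$\big|N^{-1}\#\{y\in I:E_y\le u\}-|I|F(u)\big|\le N^{-1/3}\tag{3.2}$$
for all $u$ and all intervals $I\subset[2L^4,N^2]$ of length at most $1$. We work on this event.

For a Lipschitz function $u$, (3.2) lets us replace $\sum_xk(y-x)\mathbf 1_{E_x\le u(x)}$ by $(G*F(u))(y)$, with an error $O(N^{-1/6})$. By (3.1) and the Gaussian tail,
$$X_{t+1}\le\max(X_t,L^4)+CL.\tag{3.3}$$

Doses are convex in time, and they were zero when the invasion started. So (3.1) also shows that the flux received by $y$ at time $t_y$, and its average over $[0,t_y]$, exceed $e^{-2L^2}$. For the average, distinguish whether $U_0(y)\le E_y/2$ or not.

Call a pair $(x,y)$ *active* if $|y-x|\le L^2$ and $\beta(t_y-t_x)\ge e^{-L^3}$. Inactive pairs then supply a negligible fraction of the flux at time $t_y$ and of the dose received during $[0,t_y]$. In particular, w.o.p. every individual forms an active pair with its parent. We omit inactive pairs from the computations when they only add negligible errors.

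Fix $p\in(1,1+\gamma)$, and then $\lambda,\mu$ with $\lambda_-<\lambda<\mu<\lambda_+/p$ and $\lambda<\lambda_0$. Put $c_1=c-\delta$ and $c_2=c-2\delta$, where $\delta>0$ is so small that $c_2>1$ and
$$(1+\delta)\,m_{c_2}<1\quad\text{at the points }\lambda,\ \mu\text{ and }p\mu.\tag{3.4}$$
We may decrease $\delta$ later. Choose $u_0>0$ such that $F(u_0)\le\delta$ and $F'/(1-F)\in[(1-\delta)q,(1+\delta)q]$ on $[0,u_0]$. We locate the front by
$$R_t=\max\{x:U_t(x)\ge u_0\}.$$

### 3.2 Comparison with the travelling wave

Let $\varphi(\xi)=\min(1,e^{-\lambda\xi})$. Since $\bar U(-\infty)=\infty$, we can define $\xi_0$ by $\bar U(\xi_0)=\bar e+1$.

**Lemma 3.2.** *For small $\kappa>0$, the functions $U^-=(\bar U-\kappa\varphi)_+$ and $U^+=\bar U+\kappa\varphi$ satisfy*
$$\mathcal A_{c-\delta}F(U^-)>U^-,\qquad\mathcal A_{c+\delta}F(U^+)<U^+\qquad\text{on }[\xi_0,\infty).$$
*Moreover, $U^-$ vanishes beyond some point $\xi_1$.*

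**Proof.** By monotonicity, $\mathcal A_{c-\delta}F(\bar U)>\bar U>\mathcal A_{c+\delta}F(\bar U)$. For $\kappa\le1$ we have $|F(U^\pm)-F(\bar U)|\le\kappa F^*\varphi$, where $F^*$ is bounded, independent of $\kappa$, and tends to $q$ at $+\infty$. By dominated convergence, for $v=c\pm\delta$,
$$\mathcal A_v(F^*\varphi)=(m_v(\lambda)+o(1))\,\varphi<\varphi$$
on a right half-line independent of $\kappa$. The inequalities follow there. On the remaining compact interval they hold for small $\kappa$. The last assertion follows from $\lambda<\lambda_0$. $\square$

**Lemma 3.3.** *Suppose that $U_s(x)\ge u_0$ with $x\ge3L^4$. Then at every time $t\ge s$, the interval $[x,x+c_1(t-s)-C]$ is fully occupied, and $R_t\ge x+c_1(t-s)-C$. Moreover, $R_t\ge c_1t-CL^4$ for $t\ge CL^4$.*

**Proof.** Up to a negligible term, at least half of the dose at $x$ comes from one side of $x$. Hence $U_s\ge u_0/5$ on a unit interval with endpoint $x$. By (3.2), a fixed fraction of this interval is occupied. Thresholds are bounded and adults remain fertile, so any fixed neighborhood of $x$ fills in bounded time.

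Choose $\ell>|\xi_0|+|\xi_1|$ so large that the first inequality of Lemma 3.2 persists on $[\xi_0,\xi_1]$ when the integral is restricted to $|z|,a\le\ell$. After increasing $s$ by a constant, we may assume that $[x-2\ell,x+2\ell]$ is full from time $s-\ell$ on. Put $\xi=y-x-c_1(t-s)$.

We claim that for $t\ge s-\ell$, every site $y\ge x-2\ell$ with $E_y\le U^-(\xi)$ is occupied at time $t$. This is clear up to time $s$. If it holds up to time $t-1$, then (3.2) gives $U_t(y)\ge U^-(\xi)$ for $\xi\in[\xi_0,\xi_1]$. A site with $\xi<\xi_0$ either lies in the initial interval or had $\xi=\xi_0$ earlier, and $U^-(\xi_0)\ge\bar e$. This proves the claim and the first two assertions.

Finally, a unit interval next to an occupied half-line fills in bounded time. So all sites up to $4L^4$ are occupied at time $CL^4$, and the last assertion follows. $\square$

### 3.3 Branching processes at the leading edge

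An individual $y$ born after time $0$ is a *pioneer* if $E_y<u_0$, and is *inner* otherwise. It is a *root* if it is inner or if its parent is initial. The *clan* of a root consists of the root and its descendants through pioneers only.

Given the past, a vacant site $y$ with $U_t(y)<u_0$ is colonized by a child of $x$ at rate
$$\frac{F'(U_t(y))}{1-F(U_t(y))}\,k(y-x)\,\beta(t-t_x).\tag{3.5}$$
We can therefore construct the clans by thinning independent branching processes $\mathcal T_y$, one attached to each site. In $\mathcal T_y$, each particle has children at displacement $z$ and age $a$ with Poisson intensity $(1+\delta)qk(z)\beta(a)\,da$. The process $\mathcal T_y$ is started if and when $y$ becomes a root.

The parents of inner individuals play no role in this construction. Let $\mathcal H$ be the $\sigma$-field generated by everything except these parents and the mutations. Given $\mathcal H$, they are independent with laws $P_y$.

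For $w\in\mathcal T_y$, let $V(w)$ be the sum of $z-c_2a$ over the births leading from the root to $w$. The variables
$$\mathcal W_y=\sum_{w\in\mathcal T_y}e^{\mu V(w)}$$
are independent and identically distributed.

**Lemma 3.4.** *We have $\mathbb E\mathcal W_y^p\le C$. For a suitable constant $C_0$ and every cell $I$,*
$$\mathbb P\Big(\sum_{y\in I}\mathcal W_y>C_0N\Big)\le CN^{1-p}.$$

**Proof.** We use the inequality $\mathbb E|\sum Z_i|^p\le2\sum\mathbb E|Z_i|^p$, valid for independent centered variables and $1\le p\le2$ [2]. Let $W_n$ be the contribution of generation $n$ to $\mathcal W_y$. By (3.4), for large $N$, the expected sums of $e^{\mu V}$ and $e^{p\mu V}$ over the first generation are at most some $b<1$. Also, $W_1$ has bounded variance. Conditioning on generation $n$ gives
$$\|W_{n+1}\|_p\le b\|W_n\|_p+Cb^{n/p},$$
so $\sum_n\|W_n\|_p\le C$. The second assertion follows from the same inequality and Markov's inequality. $\square$

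In particular, w.o.p. $\mathcal W_y\le e^{L^2}$ for all $y\in[0,N^2]$.

Roots $y\ge3L^4$ are inner, since they form active pairs with their parents. By Lemma 3.3, they satisfy $R_t-y\ge c_1(t-t_y)-C$. Hence, with $\nu=\mu(1-c_2/c_1)>0$, every member $w$ of such a clan satisfies
$$e^{\mu(w-R_t)}\le Ce^{\mu V(w)}e^{-\nu(R_t-y)}\qquad(t\ge t_w).\tag{3.6}$$
The members of the other clans lie to the left of $R_t-\delta t/2$ for $t\ge L^5$, by the last assertion of Lemma 3.3.

**Lemma 3.5.** *W.o.p., for all $t\ge L^7$, every site to the left of $R_t-CL^3$ is occupied and $X_t\le R_t+CL^2$. Every individual $w$ born after time $L^7$ has an inner root $y$ with $|w-y|+|t_w-t_y|\le CL^3$.*

**Proof.** For $t\ge L^5$, (3.6) gives $X_t\le R_t+CL^2$. With (3.3), this yields $R_{t+1}\le R_t+CL^2$. By Lemma 3.3, the interval $[R_t,R_{t+1}]$ is full at time $t+CL^2$. During this delay, $X$ advances by at most $CL^3$. The sites to the left of $R_{L^5}\le CL^6$ are full at time $CL^6$. This proves the first sentence.

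For the second, apply (3.6) at $t=t_w$, when $w\ge R_t-CL^3$. We get $R_t-y\le CL^3$, and Lemma 3.3 bounds $t_w-t_y$. $\square$

We shall often use the following consequences, valid after time $L^7$. Two individuals at distance $d$ are born at most $d/c_1+CL^3$ apart. An ancestor lies at most $CL^3$ to the right of its descendant. A lineage contains $\lesssim1$ individuals in any interval of length $\lesssim1$.

## 4 Genealogy of the neutral front

In this section, the locations considered lie in $[h,N^{4/3}]$. We work on the intersection of the overwhelming events of Section 3.

A point $x$ is *calm* if $\sum_{y\in I}\mathcal W_y\le C_0N$ for every cell $I$ within $3L^4$ of $x$. By Lemma 3.4,
$$\mathbb P(x\text{ is not calm})\lesssim N^{1-p},\tag{4.1}$$
and these events are independent for points $L^5$ apart.

**Lemma 4.1.** *Let $x$ be calm. For times $s\le t$ at which $R$ is within $L^4$ of $x$,*
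$$R_t\le R_s+(c+\delta)(t-s)+C,\tag{4.2}$$
*and all sites to the left of $R_t-C$ are occupied at time $t-2$.*

**Proof.** Summing (3.6) over the clans gives $\sum_{t_w\le u}e^{\mu(w-R_u)}\le CN$ whenever $|R_u-x|\le2L^4$. Distant cells are controlled by $\mathcal W_y\le e^{L^2}$. Apart from a Gaussian tail due to initial individuals,
$$U_t(y)=\int_0^t\beta(t-u)\sum_{0<t_w\le u}k(y-w)\,du .$$
We have $k(z)\le CN^{-1}e^{-\mu z}$, and $R$ grows at least linearly. Hence, for $y\ge R_s$,
$$\text{the part of }U_t(y)\text{ coming from }u\le s\text{ is at most }Ce^{-\mu(y-R_s)}.\tag{4.3}$$
Times with $R_u<x-2L^4$ are covered by the Gaussian tail.

Since $\beta$ vanishes on $[0,1]$, taking $s=t-1$ gives $U_t(y)\le Ce^{-\mu(y-R_{t-1})}$, and therefore $R_t\le R_{t-1}+C$. By Lemma 3.3, each interval $[R_{u-1},R_u]$ then fills in bounded time. Together with Lemma 3.5, this proves the second assertion.

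For (4.2), put $\xi=y-R_s-D-(c+\delta)(t-s)$, with $D$ to be chosen. We show by induction over unit time intervals that $U_t(y)\le U^+(\xi)$ whenever $\xi\ge\xi_0$.

The induction hypothesis bounds the coordinate $\xi$ of $R_{t-1}$ by a constant independent of $D$. Thus $U_t(y)\le Ce^{-\mu\xi}\le\kappa\varphi(\xi)$ for $\xi$ larger than a constant $\xi_2$, since $\mu>\lambda$. For $\xi\in[\xi_0,\xi_2]$, (3.2) and (4.3) give
$$U_t(y)\le\mathcal A_{c+\delta}F(U^+)(\xi)+CL^4N^{-1/6}+Ce^{-\mu(D+\xi_0)}.$$
By Lemma 3.2, this is less than $U^+(\xi)$ for a large constant $D$. $\square$

**Lemma 4.2.** *Let $x$ be calm, and condition on $\mathcal H$. Consider a lineage starting to the right of $x+L^4$, and let $\bar g(w)$ be the probability that it contains $w$. The following holds for cells and roots within $L^4/2$ of $x$.*

*1) For each cell $I$, with probability at least $1/2$ the lineage reaches an inner individual from which every site of $I$ is chosen with probability at least $1/(CN)$.*

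*2) If the clan of the root $y$ has $n_y$ members, then*
$$\frac{n_y}{CN}\le\bar g(y)\le\frac{C\,\mathcal W_y}{N}.$$

**Proof.** By Lemma 4.1, an inner individual $y'$ near $x$ is born within distance $C$ of $R_{t_{y'}}$, and it then receives a flux between $1/C$ and $2$. By (3.6), the probability that its parent belongs to the clan of $y$ is at most
$$\frac CN\sum_{w\in\text{clan of }y}e^{\mu(w-y')}\le\frac CN\,\mathcal W_y\,e^{-\nu(y'-y)},\tag{4.4}$$
and it vanishes unless $y\le y'+C$. The inner individuals of a cell are born within a bounded time of each other, so a lineage contains at most $C$ of them. Summing (4.4) over $y'$ gives the upper bound in 2).

In the same way, calmness and (4.4) show that the successive roots on the lineage jump over an interval $[a,a+D]$ with probability at most $Ce^{-\nu D}$. This is less than $1/2$ for a suitable constant $D$. Take $a$ at a large constant distance to the right of $I$. When an inner individual of $[a,a+D]$ is born, every site of $I$ is occupied and has age at least $2$. This proves 1).

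By 1), each member of a clan is reached directly from an inner individual with probability at least $1/(CN)$. A lineage enters a clan at most once, which gives the lower bound in 2). $\square$

We shall need the following theorem of Aïdékon, Hu and Zindy [1, Theorem 1], in a special case. Consider a branching random walk started at $0$ and killed below $0$. Suppose that its displacements form a Poisson process with a bounded, compactly supported density. Suppose also that the Laplace transform of this density exceeds $1$ at $0$ and equals $1$ at two points $0<\rho_-<\rho_+$. Then the total progeny $Z$ satisfies
$$\mathbb P(Z>n)\sim C\,n^{-\rho_+/\rho_-}\quad\text{with }C>0.\tag{4.5}$$

Let $r(y)$ be the probability, given the thresholds, that two independent copies of the lineage of $y$ share an individual other than $y$ within distance $20h$ of $y$.

**Proposition 4.3.**

*1) (Mixing.) W.o.p. the thresholds have the following property. For every $a$ and all $x,x'\ge a+h$, the parts of the lineages of $x$ and $x'$ that follow their first entrance into $(-\infty,a]$ have laws at negligible total variation distance.*

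*2) (Coalescence.) For each $\varepsilon'>0$ and $a\ge2N^{\gamma+\varepsilon'}$, w.o.p. the individuals of $[a-h,a+h]$ have a common ancestor to the right of $a-N^{\gamma+\varepsilon'}$.*

*3) (Absence of early coalescence.) Let $g=g_x$ for a fixed site $x$, and let $I$ be a cell at least $h$ to the left of $x$. Then*
$$\mathbb E\sum_{w\in I}g(w)^p\lesssim N^{1-p}.$$

*4) If $p\ge1+\gamma-\varepsilon$ and $I\subset[30h,x-30h]$, then*
$$\mathbb E\sum_{y\in I}g(y)r(y)\lesssim N^{-\gamma^2/12}.$$

**Proof.** 1) W.o.p., at least half of the $L^4-1$ points $a+jL^5$ inside $(a,a+h)$ are calm. Condition on $\mathcal H$. At each calm point, Lemma 4.2-1) lets us couple the two lineages so that they reach the same individual with probability at least $1/C$. They move together afterwards. The coupling fails with probability at most $e^{-L^4/C}$. Averaging over $\mathcal H$ given the thresholds proves 1).

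2) By a union bound, it suffices to consider two lineages. Given $\mathcal H$, they are independent until they meet. We examine points $L^5$ apart.

If $\alpha\ge2$, Lemma 4.2-1) shows that they meet near each calm point with conditional probability at least $1/(CN)$. This is enough, since $\gamma=1$.

Let now $\alpha<2$, and take $\varepsilon'$ small. We look for large clans. By (4.2), near a calm point the clan of an inner root $y$ stays ahead of $R_t$ as long as it stays above the line $y+(c+\delta)(t-t_y)+C$. Ahead of $R_t$, the first factor in (3.5) is at least $(1-\delta)q$. By (3.2), at most a fraction $2\delta$ of any interval of length $\delta$ there is occupied.

Group the possible birth sites into intervals of length $\delta$. The children of a clan member then dominate a Poisson process with intensity
$$q_\delta\,G(z)\beta(a)\mathbf 1_{\{|z|,\,a\le\delta^{-1/2}\}}\,dz\,da,$$
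up to an error at most $\delta$ on positions, where $q_\delta\to q$ as $\delta\to0$. Generations last at least one time unit, so this error is absorbed by using the displacements $z-(c+2\delta)a$.

The root has a child well above the line with probability at least $1/C$. From that child on, the clan contains a copy of the killed branching random walk with these displacements. If the bounds on $R_t$ or on the occupied fraction ever fail, we continue this walk with independent randomness. We do this for the first $\lfloor N/2\rfloor$ inner individuals born in the cell of each point considered. We obtain independent copies, which we include in $\mathcal H$. W.o.p. each has at most $L^2$ generations, so it stays within the range of Lemma 4.1.

As $\delta\to0$, the ratio $\rho_+/\rho_-$ of this walk tends to $\alpha$. Take $p$ close to $\alpha$, and then $\delta$ small. By (4.5), one copy has more than $N^{1-\varepsilon'}$ particles with probability at least $N^{-\alpha+\varepsilon'/2}$. So a given cell carries such a copy with probability at least $N^{-\gamma+\varepsilon'/2}/C$. By (4.1), the probability that the point is not calm is at most $N^{-\gamma+\varepsilon'/4}$.

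Apply Chernoff's bound separately to these two families of events. W.o.p., a stretch of length $N^{\gamma+3\varepsilon'}$ contains at least $N^{3\varepsilon'}$ calm points with a clan of size at least $N^{1-\varepsilon'}$. By Lemma 4.2-2), both lineages enter such a clan with conditional probability at least $N^{-2\varepsilon'}/C$. They therefore coalesce w.o.p. Since $\varepsilon'$ is arbitrary, 2) follows.

3) By Jensen's inequality, we may replace $g$ by $\bar g$. If $w$ belongs to the clan of $y$, then $\bar g(w)\le\bar g(y)$, and the sum of $\bar g$ over the clan is $\lesssim\bar g(y)$. If $I$ is calm, Lemmas 3.5 and 4.2 therefore give
$$\sum_{w\in I}\bar g(w)^p\lesssim\sum_{\operatorname{dist}(y,I)\le CL^3}(\mathcal W_y/N)^p,$$
and the right side has expectation $\lesssim N^{1-p}$. Otherwise the sum is $\lesssim1$, and (4.1) applies.

4) By Lemma 4.2-1), (4.1) and Markov's inequality, outside an event of probability $\lesssim N^{1-p}$ we have $g\ge1/(CN)$ within distance $L^3$ of $I$.

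Active parents have age $\lesssim1$, so the flux received by $y$ at its birth is $\gtrsim E_y$. Thus $P_y(x')\lesssim1/(NE_y)\lesssim g(x')/E_y$ for $y\in I$ and active $x'$. By the Markov property, $g_y(w)\lesssim g(w)/E_y$ up to negligible terms. Hence
$$r(y)\lesssim E_y^{-2}\sum_{|w-y|\le20h}g(w)^2 .$$
Since $g^2\le g^p$, 3) shows that the sites with $E_y\ge N^{-\gamma/4}$ contribute $\lesssim N^{\gamma/2+1-p}$. For the other sites, Hölder's inequality and 3) give
$$\mathbb E\sum_{y\in I}g(y)\mathbf 1_{E_y<N^{-\gamma/4}}\lesssim N^{(1-p)/p}\big(N^{1-\gamma/4}\big)^{(p-1)/p}\le N^{-\gamma^2/12}.\qquad\square$$

## 5 Weak selection approximation for a large trait

Take $p=1+\gamma-\varepsilon$, and let $T$ be a site with $N^{\gamma+\varepsilon}/10\le T\le10N^{\gamma+\varepsilon}$. We consider the individuals born before time $3T$ in the neutral system. They include all sites up to $2T+h$.

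We now let the traits act on dispersal. Put $\bar\eta=\Delta/\theta$, and let $\eta_x$ be the projection of $(\theta_x-\theta)/\theta$ onto $[-\bar\eta,\bar\eta]$. In the *clipped system*, an individual $x\ge-L^4$ disperses as if its trait were $\theta(1+\eta_x)$. This system agrees with the true one until a projection takes effect.

We mark its birth times, parent laws and expectations with a star. It uses the same thresholds as the neutral system. For $|z|\le L^2$, its kernel is
$$k(z)\big(1+S(z)\eta_x+O(L^8\bar\eta^2)\big),\qquad S(z)=\frac{z^2-1}2.\tag{5.1}$$
Note that $\bar\eta T\le CN^{-0.4}$. In the next two lemmas the thresholds are fixed in an event of overwhelming probability.

**Lemma 5.1.** *Whatever the choices of parents and the mutations, $|t_y^*-t_y|\le N^{-1/3}$, and inactive pairs have negligible probability under $P_y^*$. For active pairs,*
$$P_y^*(x)=P_y(x)\Big(1+a_{xy}-\sum_{x'}P_y(x')a_{x'y}+O(L^C\bar\eta^2)\Big),\tag{5.2}$$
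*where*
$$a_{xy}=S(y-x)\eta_x+\sum_wB_{xy}(w)\eta_w .$$
*The coefficients $B_{xy}$ depend only on the thresholds and the initial state, and*
$$|B_{xy}(w)|\lesssim\big(g_x(w)+g_y(w)\big)\mathbf 1_{|w-y|\le4h}.$$

**Proof.** The dose sent by an individual is convex in time. By induction over unit time intervals, multiplying all fluxes by a constant $b$ therefore multiplies each birth time by a factor between $1$ and $1/b$. Birth times are also monotone in the fluxes. By (5.1), $d_y=t_y^*-t_y$ satisfies $|d_y|\lesssim\bar\eta T$. We set $d_x=0$ for initial individuals.

By (H-1), the inactive pairs remain negligible. For an active pair, with $\beta$ and $\beta'$ evaluated at $t_y-t_x$, we have $|\beta'|/\beta\lesssim1$ and
$$\beta(t_y^*-t_x^*)=\beta\cdot\Big(1+\frac{\beta'}\beta(d_y-d_x)+O(L^CD^2)\Big).\tag{5.3}$$
Here $D\le2N^{-1/3}$ is the maximum of $|d_y-d_x|$ over active pairs.

In both systems the dose at $y$ equals $E_y$ at the birth time. Expand this identity and divide by the neutral flux. This gives
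$$d_y=\sum_xP_y(x)\big(d_x-\tau_{xy}S(y-x)\eta_x\big)+O\big(L^C(\bar\eta^2+D^2)\big),$$
where
$$\tau_{xy}=\frac{\int_0^{t_y}\beta(u-t_x)\,du}{\beta(t_y-t_x)}\lesssim1$$
by Lemma 3.5. Iterating, $d_y$ is the expected sum, along the neutral lineage of $y$, of the terms $-\tau S\eta$ and of the error terms.

Take an active pair $(x,y)$. If $y\ge3h$, Proposition 4.3-1) shows that the parts of the sums for $d_x$ and $d_y$ after entrance into $(-\infty,y-2h]$ cancel, up to a negligible error. If $y<3h$, both lineages have $\lesssim1$ steps. In either case,
$$d_y-d_x=\sum_wB'_{xy}(w)\eta_w+O\big(L^C(\bar\eta^2+D^2)\big),$$
where $B'$ satisfies the bound stated for $B$. Hence $D\lesssim\bar\eta+D^2$, which forces $D\lesssim\bar\eta$. Substituting into (5.3), multiplying by (5.1) and normalizing gives (5.2). $\square$

**Lemma 5.2.** *Every event determined by the lineages of two given sites and the mutations on them satisfies*
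$$\mathbb P^*(\cdot)\le(1+N^{-1/3})\,\mathbb P(\cdot)+\text{negligible}.$$

**Proof.** An outcome prescribes at most $6T+2$ parents and mutations. Each parent is chosen once. By (5.2), an active parent is chosen with conditional probability at most $(1+L^C\bar\eta)P_y(x)$, whatever the past. The product of the extra factors is at most $1+N^{-1/3}$. $\square$

We can now state the main estimate. Probabilities and expectations in it include the thresholds.

**Proposition 5.3.** *Start the true process from an admissible state, and let $\tau$ be the first time at which all sites up to $T$ are occupied.*

*1) W.o.p., $T/L^2\le\tau\le T$ and $X_\tau\le T+CL^3$. All individuals born during $(0,5T/2]$ have traits within $\Delta$ of $\theta$. The traits in $[T-2L^4,T+2L^4]$ are within $N^{\gamma/2+\varepsilon/4}$ of each other.*

*2) Let $Z$ be the projection of $\theta_{2T}-\theta_T$ onto $[-2\Delta,2\Delta]$. Then*
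$$\frac{T}{\theta}N^{\gamma-3\varepsilon}\le\mathbb EZ\le\frac T\theta N^{\gamma+3\varepsilon}.$$

**Proof.** In the neutral system the mutations are independent of the genealogy. So w.o.p. their sum over any $n\le3T+1$ consecutive steps of any lineage is at most $L\sqrt n$ in absolute value. By Lemma 5.2 the same holds in the clipped system. Since $L\sqrt T=o(\Delta)$, no projection takes effect w.o.p.

Proposition 4.3-2), with $\varepsilon'=\varepsilon/4$, transfers in the same way and gives the last assertion of 1). The bounds on $\tau$ and $X_\tau$ follow from (3.3) and Lemmas 3.3, 3.5 and 5.1.

For 2), we may work with the clipped system and ignore the projections, since all traits involved are bounded by a power of $N$. In Steps 1 to 4 we condition on the thresholds.

*Step 1: reduction to one generation.* For any function $f$ and any new individual $x$, Dynkin's formula for the neutral lineage reads
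$$f(x)=\sum_{w\text{ initial}}g_x(w)f(w)+\sum_{y\text{ new}}\big(g_x(y)+\mathbf 1_{y=x}\big)\big(f(y)-P_yf\big).$$
Apply it to the random function $w\mapsto\theta_w$. Mutations are centered, so the conditional mean of $\theta_y$ just before its birth is $P_y^*\theta_\cdot$. By (5.2), $e_y:=\mathbb E^*[\theta_y-P_y\theta_\cdot]$ satisfies
$$e_y=\sum_{x,x'}P_y(x)P_y(x')\,\mathbb E^*\big[(\theta_x-\theta_{x'})a_{xy}\big]+O(L^C\bar\eta^2\Delta).\tag{5.4}$$
In particular, $|e_y|\lesssim\Delta^2/\theta$.

Subtract the formulas for $x=2T$ and $x=T$, and put $g=g_{2T}$. By mixing, the terms to the left of $T-2h$ cancel up to a negligible error. Thus
$$\mathbb E^*[\theta_{2T}-\theta_T]=\sum_I\sum_{y\in I}g(y)e_y+O(L^C\Delta^2/\theta),\tag{5.5}$$
where $I$ runs over consecutive intervals of length $h$ covering $[T+40h,2T-40h]$. This already gives the upper bound in 2).

*Step 2: covariances.* Fix one such interval $I=[a,a+h)$. Let $\mathcal P$ be the set of individuals born before the site $a-8h$ in the neutral system. This set contains the ancestors of its members. Let $v$ be the law of the first point of $\mathcal P$ on the lineage of $2T$. Write $\phi_w=\theta_w-\theta$, and define the neutral expectations
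$$M_I=\mathbb E\big[(v\phi)^2\big],\qquad V_I=\mathbb E\big[v(\phi^2)-(v\phi)^2\big].$$

Take $w,w'\in[a-5h,a+5h]$. By mixing, each of their lineages enters $\mathcal P$ with law $v$, up to a negligible error. The entrance points are independent of the traits in $\mathcal P$, and are reached in $\lesssim1$ steps. Let $\pi(w,w')$ be the probability that independent lineages from $w$ and $w'$, starting points included, share an individual to the right of $a-9h$. Using Lemma 5.2 to pass from $\mathbb E$ to $\mathbb E^*$, we obtain
$$\begin{aligned}\mathbb E^*[\phi_w^2]&=M_I+V_I+O(L^C\Delta+\Delta^2N^{-1/3}),\\ \mathbb E^*[\phi_w\phi_{w'}]&=M_I+O\big(L^C\Delta+\Delta^2N^{-1/3}+\Delta^2\pi(w,w')\big).\end{aligned}\tag{5.6}$$

*Step 3: the birth times do not contribute to the main term.* Insert (5.6) into (5.4). The terms $M_I$ cancel. The part $S(y-x)\eta_x$ of $a_{xy}$ produces $V_I\,S(y-x)/\theta$. The part involving $B_{xy}$ produces only error terms.

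To bound them, run two independent lineages from $y$. The averages over $x,x'$ of
$$\pi(x,x'),\qquad\sum_wg_y(w)\pi(x,w),\qquad\sum_w\big(g_x(w)+g_y(w)\big)\pi(x',w),$$
with $|w-y|\le4h$, are all $\lesssim r(y)$. Indeed, each counts meetings of these two lineages, with multiplicity $\lesssim1$. Likewise, $\sum_wg_x(w)\pi(x,w)\lesssim r(x)$. Therefore, for $y\in I$,
$$\theta e_y=V_I\sum_xP_y(x)S(y-x)+O\Big(L^C\big[\Delta+\Delta^2\big(N^{-1/3}+r(y)+P_yr\big)\big]\Big).\tag{5.7}$$

We have $\sum_yg(y)P_y(x)\le g(x)$. By Proposition 4.3-4), the errors in (5.7), summed as in (5.5) and averaged over the thresholds, are
$$\lesssim T\big(\Delta+\Delta^2N^{-\gamma^2/12}\big)=o(TN^{\gamma-3\varepsilon}),$$
because $\varepsilon\le\gamma^2/100$.

*Step 4: selection favors dispersal.* The quantity
$$\Sigma_I=\sum_{y\in I}g(y)\sum_xP_y(x)S(y-x)$$
is the expected sum of $S(z_i)$ over the steps $z_i$ made by the lineage from points of $I$. By Lemma 3.5, up to an error $O(L^7)$ we may instead sum over the $n$ steps between its first entrances into $(-\infty,a+h)$ and $(-\infty,a)$.

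These steps cover a distance $(1+o(1))h$. They take a time at most $h/c_1+CL^3$, so $n\le h/c_2$. By the Cauchy–Schwarz inequality,
$$2\sum_iS(z_i)\ge\frac{(\sum_iz_i)^2}n-n\ge\Big(c_2-\frac1{c_2}+o(1)\Big)h .$$
Since $c_2>1$, we get $\Sigma_I\ge h/C$.

*Step 5: the variance is large.* The quantity $2V_I$ is the mean squared difference of the traits of two individuals drawn independently from $v$. It is at least $\sigma^2$ times the expected number of new ancestors of the first which are not ancestors of the second.

By Proposition 4.3-3), two independent copies of the lineage of $2T$ share an individual in $[a-N^{\gamma-2\varepsilon},a]$ with probability
$$\lesssim N^{\gamma-2\varepsilon}N^{1-p}=N^{-\varepsilon}.$$
When they do not, each has $\gtrsim N^{\gamma-2\varepsilon}$ unshared steps in $\mathcal P$. The average of $V_I$ over the thresholds is therefore $\gtrsim N^{\gamma-2\varepsilon}$.

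Combining this with (5.5), (5.7) and Step 4 gives the lower bound in 2). $\square$

## 6 Long time behavior

**Proof** (of Theorem 2.2). We return to the original unit of length, and follow the process through stages during which the trait doubles.

Suppose that a stage starts from an admissible state with origin $y_0$ and large reference trait $\bar\theta=\theta_{y_0}$. Suppose also that all traits are at most $3\bar\theta/2$, and that the elapsed time is at most $\bar\theta^{2}$. The initial condition is such a state if $\theta_0$ is large. Put
$$N=K\sqrt{\bar\theta},\qquad T=N^{\gamma+\varepsilon},\qquad\Delta=N^{\gamma/2+\varepsilon}.$$
Let $\ell$ be the site nearest to $T\sqrt{\bar\theta}$, and set $y_n=y_0+n\ell$ and $\Theta_n=\theta_{y_n}$. Let $\mathcal G_n$ be the history up to the first time at which all sites up to $y_n$ are occupied. The stage ends at the first $n$ such that $\Theta_n\notin[\bar\theta/2,2\bar\theta]$. Put
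$$b_\pm=\frac T{\bar\theta}N^{\gamma\pm4\varepsilon},\qquad n_*=2\bar\theta/b_- .$$

By Proposition 5.3-1) and a union bound, w.o.p. the state at step $n\le n_*$ is admissible for $\Theta_n$ until the stage ends. We stop at the first failure.

By Proposition 5.3-2), the projected increment $\Theta_{n+2}-\Theta_{n+1}$ has conditional mean in $[b_-,b_+]$ given $\mathcal G_n$. It is $\mathcal G_{n+2}$-measurable and bounded by $C\Delta$. Apply Azuma's inequality separately to even and odd $n$. W.o.p., for all $n\le n_*$ up to the end of the stage,
$$nb_--o(\bar\theta)\le\Theta_n-\bar\theta\le nb_++o(\bar\theta),$$
since $L\Delta\sqrt{n_*}\le CL\bar\theta N^{-\gamma/2+5\varepsilon/2}=o(\bar\theta)$.

Thus w.o.p. the stage ends through the upper boundary, after a number $n$ of steps with $nT=\bar\theta^{2}N^{-\gamma+O(\varepsilon)}$. By Proposition 5.3-1), its duration and the distance covered are respectively
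$$\bar\theta^{\,2-\gamma/2+O(\varepsilon)}\qquad\text{and}\qquad\bar\theta^{\,5/2-\gamma/2+O(\varepsilon)}.\tag{6.1}$$
Throughout the stage, $\theta_{X_t}$ is of order $\bar\theta$ and $X_t-Y_t\le2\ell$.

The final state can start the next stage, with a reference trait $(2+o(1))\bar\theta$. By the last assertion of Proposition 5.3-1), it is even admissible with $\varepsilon/2$ in place of $\varepsilon$.

Let $\varepsilon_j=2^{-j}\gamma^2/100$. Choose levels $\theta^{(j)}$, with $\theta^{(j+1)}\ge4\theta^{(j)}$, such that a stage with $\bar\theta\ge\theta^{(j)}$ and $\varepsilon=\varepsilon_j$ fails with probability at most $\bar\theta^{-j}$. Use $\varepsilon_j$ for the stages with $\theta^{(j)}\le\bar\theta<\theta^{(j+1)}$. For every $A$, the probability that some stage fails is at most $C_A\theta_0^{-A}$.

If no stage fails, the reference traits grow geometrically and $\varepsilon\to0$. Summing (6.1) over the stages gives
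$$t=\theta_{X_t}^{\,2-\gamma/2+o(1)},\qquad X_t=\theta_{X_t}^{\,5/2-\gamma/2+o(1)},$$
and also $\ell=o(X_t)$. The theorem follows. $\square$

**Proof** (of Proposition 2.3). We argue by contradiction, following the scheme of [8]. Choose $u$ such that $F'\ge q/2$ on $[0,u]$, and $a_1$ such that $\frac q2\int_1^{a_1}\beta\ge e^2$. Suppose that $\bar R_t=o(t^{3/2})$.

Consider a random lineage whose generation times have density proportional to $\beta$ on $[1,a_1]$. Its trait moves according to $Q$, and its displacements have law $G_\theta$, where $\theta$ is the current trait. Start it from the positive mass of births occurring during $[2,3]$ in a unit interval far to the right.

Let $\Omega_j$ be the event that its first $j$ births occur to the right of $\max(0,\bar R)$, and that the last one occurs to the left of $j^2$. Iterating (2.1), the total mass born in $[0,j^2]$ is at least $e^{2j}\mathbb P(\Omega_j)/C$.

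Tilt the law so that mutations have mean $b$ and displacements have mean $b\sqrt\theta$, with $b>0$ small. Under the tilted law, the position after $j$ generations is almost surely asymptotic to a positive multiple of $j^{3/2}$. The log-likelihood ratio is asymptotic to $O(b^2)j$. If the starting interval is far enough to the right, $\Omega_j$ has tilted probability at least $1/2$ for all large $j$. For small $b$, it follows that $\mathbb P(\Omega_j)\ge e^{-j}$ for large $j$.

But the mass ever born per unit length is $F(U(\infty,x))\le1$. Hence $e^j\le Cj^2$ for all large $j$, a contradiction. $\square$
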